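\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Regularity for Navier--Stokes with one vanishing vorticity component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study strong solutions of the three-dimensional Navier--Stokes equations whose vorticity is parallel to a fixed plane. Axisymmetric flows without swirl are of this kind, and their global regularity is classical. Without symmetry, Chae and Choe proved a regularity criterion involving two components of the vorticity. For one component the question has remained open, even when that component is zero. We settle this case: on $\R^3$ or $\T^3$, a strong solution with one vanishing vorticity component is global. No symmetry, smallness or Type I bound is assumed. The proof is local in space.
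\end{abstract}

\section{Introduction}

Let $\mathbb D$ be $\R^3$ or $\T^3$. We are concerned with the incompressible Navier--Stokes system
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_tv+v\cdot\nabla v-\Delta v+\nabla P=0,&& x\in\mathbb D,\ t>0,\\
&\dive v=0,&& x\in\mathbb D,\ t>0,\\
&v|_{t=0}=v_0,&& x\in\mathbb D,
\end{aligned}
\right.
\end{equation}
for the velocity $v$ and the pressure $P$. The vorticity is $\Omega=\curl v$. The system is preserved by
\[
v\mapsto\lambda v(\lambda x,\lambda^2t),\qquad P\mapsto\lambda^2P(\lambda x,\lambda^2t),
\]
and a quantity is called critical if this scaling leaves it unchanged. The energy is supercritical, so one asks how little additional information on a solution is enough to exclude blow-up.

One component of the \emph{velocity} is enough. Chemin and Zhang \cite{CZ}, Chemin, Zhang and Zhang \cite{CZZ}, and Han, Lei, Li and Zhao \cite{HLLZ} obtained regularity from the critical condition $v\cdot e\in L^p_t\dot H^{\frac12+\frac2p}$, the last paper covering $2\le p<\infty$. See \cite{CW,WWZ} for conditions of Serrin type and \cite{GXZ,LYZ} for recent developments.

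Much less is known for the \emph{vorticity}. Chae and Choe \cite{CC} proved a critical criterion for two of its components. Whether one component suffices is a well-known open problem, see \cite{Mi,NP}. To our knowledge, it has been open even under the strongest possible hypothesis,
\begin{equation}\label{planar}
\Omega\cdot e\equiv0\qquad\text{for some }e\in\mathbb S^2.
\end{equation}
This hypothesis does not remove vortex stretching. It holds for axisymmetric flows without swirl, whose regularity was proved by Ladyzhenskaya \cite{La} and by Ukhovskii and Yudovich \cite{UY} using the quantity $\Omega^\theta/r$. That quantity is not available without symmetry.

The geometric criteria do not cover \eqref{planar} either. Constantin and Fefferman \cite{CF} need regularity of the direction of $\Omega$. Lei, Ren and Tian \cite{LRT} need $\Omega$ to lie in a double cone, and a plane is contained in no double cone. The stationary Liouville problem under \eqref{planar} is the subject of the recent preprint \cite{St}.

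Our main result is that \eqref{planar} prevents blow-up.

\begin{thm}\label{main}
Let $v_0\in H^1(\mathbb D)$ be divergence free, and let $v\in C([0,T^*);H^1)$ be the maximal strong solution of \eqref{NS}. Suppose that for some $e\in\mathbb S^2$ the function $\Omega\cdot e$ vanishes on a nonempty open subset of $\mathbb D\times(0,T^*)$. Then $T^*=\infty$.
\end{thm}

This follows from a local statement. The terminology is recalled in Section \ref{s2}.

\begin{thm}\label{local}
Let $(v,P)$ be a suitable weak solution in $B_1\times(-1,0)$, with $v$ real analytic in $(x,t)$ in this open set. If \eqref{planar} holds, then every point of $B_1\times\{0\}$ is regular.
\end{thm}

In the whole space the plane may depend on time.

\begin{cor}\label{span}
Let $v$ be a maximal strong solution in $H^1(\R^3)$ with $T^*<\infty$. Then, for all $t$ outside a set with no accumulation point in $(0,T^*)$, the vectors $\Omega(x,t)$, $x\in\R^3$, span $\R^3$.
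\end{cor}

\begin{rem}
Local solutions satisfying \eqref{planar} need not have any symmetry. For instance, let $a\in\R$, and let $\varphi(x_1,x_2,t)$ and $w(x_1,x_2,t)$ solve
\[
\Delta\varphi=-a,\qquad \partial_tw+\nabla\varphi\cdot\nabla w+aw=\Delta w.
\]
Then $v=(\partial_1\varphi,\partial_2\varphi,ax_3+w)$ is a solution with $\Omega^3=0$. We do not classify the solutions of \eqref{planar}, and we do not know whether those of finite energy in $\R^3$ must be axisymmetric.
\end{rem}

\begin{rem}
The proof uses the exact vanishing of $\Omega\cdot e$. It does not give a criterion of the form $\Omega\cdot e\in L^p_tL^q_x$, and that problem remains open.
\end{rem}

Let us describe the argument. From now on $e=e_3$, $x=(x_h,x_3)$, $v=(v^h,v^3)$, $\nabla_h=(\partial_1,\partial_2)$ and $\Delta_h=\partial_1^2+\partial_2^2$.

\medskip
\textbf{Step 1.} Reduction to a scalar equation.

We start from the idea behind \cite{HLLZ}, which goes back to \cite{CZ}. One takes $\omega=\Omega^3$ and $v^3$ as the unknowns, by means of
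\begin{equation}\label{BS}
v^h=\nabla_h^\perp\Delta_h^{-1}\omega-\nabla_h\Delta_h^{-1}\partial_3v^3,\qquad
\partial_t\omega+v\cdot\nabla\omega-\Delta\omega=\Omega\cdot\nabla v^3.
\end{equation}
In \cite{HLLZ}, $v^3$ is then measured with full derivatives of positive order and horizontal derivatives of negative order. We use the same reformulation with the hypothesis placed on the other unknown. When $\omega=0$, the right quantity is $\chi=\Delta_h^{-1}\Delta v^3$, and $\Omega=\curl(\chi e_3)$. The equation for $\omega$ becomes the constraint $\Omega\cdot\nabla v^3=0$, and the system reduces to
\begin{equation}\label{chi}
\partial_t\chi+v^h\cdot\nabla_h\chi+\partial_3g=\Delta\chi,\qquad \nabla_hg=v^3\nabla_h\chi.
\end{equation}

\textbf{Step 2.} Unfolding of $\chi$.

Equation \eqref{chi} suggests taking the maximum of $\chi$ over each horizontal plane and integrating in $x_3$. The result is a critical quantity. The obstacle is that $g$ may take different values at two points where the maximum is attained.

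We use analyticity to construct $\psi$ with $\nabla_h\psi=\pm\nabla_h\chi$ such that, on each plane, both $\chi$ and $g$ are single-valued functions of $\psi$. The sign is that of the reduced denominator of the two-point quotient
\[
\frac{g(\xi,x_3,t)-g(\xi',x_3,t)}{\chi(\xi,x_3,t)-\chi(\xi',x_3,t)}
\]
on the diagonal $\xi=\xi'$. This construction is the main new ingredient. Its local part is an elementary instance of the existence of primitive first integrals \cite{MM}.

\medskip
\textbf{Step 3.} A critical a priori estimate.

Let $M(x_3,t)$ be the horizontal oscillation of $\psi$. We show that $M$ is a subsolution of a one-dimensional conservation law with diffusion. Hence $\int M\,dx_3$ stays bounded, and the defect in the inequality is a finite measure $\fm$. This replaces the $L^1$ bound on $\Omega^\theta/r$ in the axisymmetric theory, see \cite{GS}. A Type I bound follows by an argument of Seregin and Zhou \cite{SZ}. The general route from a vorticity flux to a Type I bound, and then to regularity, is also the one taken in \cite{LRT}.

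\medskip
\textbf{Step 4.} Exclusion of blow-up.

We rescale at maxima of $|v|$, as in \cite{KNSS}. Since $v^3$ is constant on vortex lines, partial regularity forces the vortex lines on which $v^3$ is large to be short. One of them encloses a global extremum of $\psi$. A quantitative strong maximum principle then shows that $\fm$ has a definite amount of mass at times arbitrarily close to the singular time. This is impossible for a finite measure.

\medskip
Section \ref{s2} collects notation and known results. Steps 1 and 2 are carried out in Sections \ref{s3} and \ref{s4}. Sections \ref{s5} and \ref{s6} contain the estimates of $\psi$ and of $v$. The theorems and the corollary are proved in Section \ref{s7}.

\section{Notation and preliminaries}\label{s2}

We write $X\lesssim Y$ for $X\le CY$. Let $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. A suitable weak solution in a cylinder is a distributional solution with $v\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $P\in L^{3/2}$ that satisfies the local energy inequality. A point $z=(x,t)$ is regular if $v$ is bounded in some $Q_r(z)$, and singular otherwise. For a given centre $z$ we set
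\begin{align*}
\mathsf A(r)&=\frac1r\sup_{t-r^2<s<t}\int_{B_r(x)}|v(s)|^2,&
\mathsf E(r)&=\frac1r\int_{Q_r(z)}|\nabla v|^2,\\
\mathsf C(r)&=\frac1{r^2}\int_{Q_r(z)}|v|^3,&
\mathsf D(r)&=\frac1{r^2}\int_{Q_r(z)}|P|^{3/2}.
\end{align*}

\begin{lem}\label{known}
Suitable weak solutions have the following properties.
\begin{enumerate}
\item[(a)] \textup{(\cite{CKN,LS})} There is $\varepsilon_0>0$ such that $\mathsf C(r)+\mathsf D(r)\le\varepsilon_0$ implies $|v|\lesssim1/r$ in $Q_{r/2}(z)$. The singular points at the top time of the cylinder form a relatively closed set of one-dimensional Hausdorff measure zero.
\item[(b)] \textup{(\cite{Ser})} If $|v|\le N$ in $Q_1$ and $\|\nabla v\|_{L^2(Q_1)}\le N$, then $|\nabla^jv|\le C(j,N)$ in $Q_{1/2}$ for every $j$.
\item[(c)] \textup{(\cite{AB,RS})} Let $(v_n,P_n)$ be suitable and bounded in $L^3(Q_3)\times L^{3/2}(Q_3)$. A subsequence converges in $Q_2$, strongly in $L^3$ for $v_n$ and weakly in $L^{3/2}$ for $P_n$, to a suitable weak solution. If $x\in B_2$ and, along this subsequence, $\limsup_n\|v_n\|_{L^\infty(Q_r(x,0))}=\infty$ for all small $r$, then $(x,0)$ is singular for the limit.
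\item[(d)] \textup{(\cite{Se})} For $0<\theta\le1$,
\[
\mathsf A(r)+\mathsf E(r)\lesssim1+\mathsf C(2r)+\mathsf D(2r),\qquad
\mathsf D(\theta r)\lesssim\theta\,\mathsf D(r)+\theta^{-2}\mathsf C(r).
\]
\end{enumerate}
\end{lem}

We also use the fact that a strong solution on $\mathbb D\times[0,T^*)$ is jointly real analytic in $\mathbb D\times(0,T^*)$. See \cite{FT} for $\T^3$ and \cite{WGX} for $\R^3$.

\begin{lem}\label{coprime}
Let $U\subset\mathbb C^n$ be open, convex and invariant under conjugation. Let $a\not\equiv0$ and $b$ be holomorphic in $U$ and real on $U\cap\R^n$. Then $b/a=B/A$, where $A$ and $B$ are holomorphic in $U$, real on $U\cap\R^n$, and have relatively prime germs at every point. The set $\{A=B=0\}$ has complex codimension at least two. Locally, $A$ is unique up to a nowhere vanishing factor.
\end{lem}

\begin{proof}
Apart from reality, this is the standard consequence of the solvability of the second Cousin problem \cite[Section 7.4]{Ho}. By uniqueness, $\overline{A(\bar z)}=e^{k(z)}A(z)$ with $k$ holomorphic in $U$. On real points $k$ is purely imaginary. Multiplying $A$ and $B$ by $e^{k/2}$ makes them real there.
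\end{proof}

We call $A$ the \emph{reduced denominator} of $b/a$. The next lemma supplies the test function for Step 4.

\begin{lem}\label{barrier}
Given $N,K\ge1$ and $0<\rho\le1$, there are $K',c>0$ and a smooth $\beta\ge0$ on $\R^3\times[-1,0)$ such that
\begin{gather*}
\partial_t\beta+\Delta\beta\ge N(|\nabla\beta|+\beta),\qquad
\beta(x,t)\le(4\pi|t|)^{-3/2}e^{-|x|^2/(4|t|)},\\
\beta=0\ \text{ for }|x|\ge K',\qquad \beta(x,-\rho^2)\ge c\ \text{ for }|x|\le K+1.
\end{gather*}
\end{lem}

\begin{proof}
Put $s=-t$, and for $\lambda>0$ let
\[
E=-\lambda\big(15s^{1/2}+|x|^2s^{-1/2}\big),\qquad \phi=(4\pi s)^{-3/2}e^{-|x|^2/(4s)}e^{E}.
\]
Differentiation gives
\[
\frac{\partial_t\phi+\Delta\phi}{\phi}=\frac{3\lambda}{2\sqrt s}\Big(1+\frac{|x|^2}s\Big)+|\nabla E|^2,
\qquad \frac{|\nabla\phi|}\phi\le\frac{|x|}{2s}+|\nabla E|.
\]
Since $N|\nabla E|\le|\nabla E|^2+N^2/4$ and $s\le1$, the function $\phi$ satisfies the differential inequality when $\lambda$ is large.

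Let $\kappa>0$ be the minimum of $\phi(\cdot,-\rho^2)$ on $\{|x|\le K+1\}$. Choose a smooth convex $\Xi$ with $0\le\Xi'\le1$, $\Xi=0$ on $[0,\kappa/2]$ and $\Xi(\kappa)>0$. Then $\Xi(\phi)\le\phi\,\Xi'(\phi)\le\phi$, and $\beta=\Xi(\phi)$ has all the stated properties.
\end{proof}

\section{Reduction to $\chi$}\label{s3}

We prove Theorem \ref{local} by contradiction. After a translation, suppose that $(0,0)$ is singular. Then $\Omega\not\equiv0$, since otherwise $v$ would be harmonic in $x$ and bounded in $L^2_x$.

By Lemma \ref{known}(a), the images of the singular set under $|x_h|$ and $|x_3|$ are null. We can therefore choose a small $R$ such that no singular point has $|x_h|=R$ or $|x_3|=R$. We rescale so that $R=1$ and the solution is defined in $Q_4$. Let $D\subset\R^2$ be the open unit disc, and put
\[
\cC=D\times(-1,1),\qquad \cC_d=\{|x_h|<1-d,\ |x_3|<1-d\}.
\]
By the compactness of $\partial\cC$ and Lemma \ref{known}(b), there are $d\in(0,\frac18)$ and $C_0$ such that
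\begin{equation}\label{collar}
\sum_{j=0}^3|\nabla^jv|\le C_0\qquad\text{on }(\overline\cC\setminus\cC_{4d})\times[-1,0).
\end{equation}
Constants may depend on the solution from now on.

\begin{prop}\label{reduce}
There are real analytic functions $\chi$ and $g$ on a neighbourhood of $\overline\cC\times[-1,0)$ that satisfy \eqref{chi} and $\Omega=(\partial_2\chi,-\partial_1\chi,0)$.
\end{prop}

\begin{proof}
As $\omega=0$, the local form of \eqref{BS} is
\[
v^h=\nabla_h\varphi,\qquad \varphi=\int_0^1v^h(\sigma x_h,x_3,t)\cdot x_h\,d\sigma.
\]
Set $\chi=v^3-\partial_3\varphi$. Then $\nabla_h\chi=\nabla_hv^3-\partial_3v^h$, which gives the formula for $\Omega$ and
\[
v\cdot\nabla v=\big(-v^3\nabla_h\chi,\ v^h\cdot\nabla_h\chi\big)+\tfrac12\nabla|v|^2.
\]
By the momentum equation $\nabla P$ is analytic. Hence so is
\[
g=\partial_t\varphi-\Delta\varphi+\tfrac12|v|^2+P-P(0,t).
\]
The horizontal momentum equations read $\nabla_hg=v^3\nabla_h\chi$. Substituting $v^3=\chi+\partial_3\varphi$ in the vertical one gives the first equation in \eqref{chi}.
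\end{proof}

We write $y=(x_3,t)$ and denote points of $\overline D$ by $\xi$, $\xi'$. With $\mathcal H=\Delta_h-v^h\cdot\nabla_h$, we have
\begin{equation}\label{chi2}
\partial_t\chi+\partial_3g-\partial_3^2\chi=\mathcal H\chi,\qquad
|\mathcal H\chi|\le C_1\ \text{ for }x_h\in\partial D.
\end{equation}
The bound comes from \eqref{collar}.

\section{Unfolding of $\chi$}\label{s4}

\begin{prop}\label{unfold}
There is a locally Lipschitz function $\psi$ on $\overline\cC\times[-1,0)$ with the following properties.
\begin{enumerate}
\item[(i)] $\nabla_h\psi=\alpha\nabla_h\chi$, where $\alpha$ is locally constant and equal to $\pm1$ on the space-time set $\{\nabla_h\chi\ne0\}$. On every convex set, the Lipschitz constant of $\nabla_h\psi$ is at most that of $\nabla_h\chi$.
\item[(ii)] Let $[\psi_-(y),\psi_+(y)]$ be the range of $\psi(\cdot,y)$ on $\overline D$. For every $y$ there are Lipschitz functions $X_y$ and $G_y$ on this interval such that
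\[
\chi(\cdot,y)=X_y(\psi(\cdot,y)),\qquad g(\cdot,y)=G_y(\psi(\cdot,y)).
\]
The function $X_y$ consists of finitely many affine pieces with slopes $\pm1$.
\item[(iii)] Put $f_y=G_y'X_y'$. Then $|f_y|\le\max_{\overline D}|v^3(\cdot,y)|$, and $v^3=f_y(\psi)$ at every point of $D$ where $\nabla_h\chi\neq0$. The function
\[
\gamma(\xi,y)=\int_{\psi(0,y)}^{\psi(\xi,y)}f_y(\tau)\,d\tau
\]
is locally Lipschitz in $(\xi,y)$.
\end{enumerate}
\end{prop}

We begin with the case of one variable. A curve $\Lambda$ from an open interval to $\R^2$ is called \emph{admissible} if near each $\tau_0$ it has the form
\begin{equation}\label{adm}
\Lambda(\tau)=\Big(a_0+\epsilon h^n,\ \sum_{j\ge0}H_jh^j\Big),\qquad
h=\sgn(\tau-\tau_0)|\tau-\tau_0|^{1/n}.
\end{equation}
Here $\epsilon=\pm1$, the series is real and convergent, and the greatest common divisor of $n$ and all $j\ge1$ with $H_j\ne0$ is $1$. A curve given by \eqref{adm} has the same form, with $n=1$, at all nearby points other than $\tau_0$.

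The restriction of \eqref{adm} to either side of $\tau_0$ determines $n$, as the least common denominator of the exponents of $|\tau-\tau_0|$. It then determines $\epsilon$ and all the $H_j$. Consequently \emph{two admissible curves on an interval that agree on a nontrivial subinterval agree everywhere}.

\begin{lem}\label{oneD}
Let $a$ and $b$ be real analytic near $[0,1]$, with $a$ nonconstant. Let $A(s,s')$ be real analytic near $[0,1]^2$, and suppose that at each diagonal point it is a reduced denominator of
\[
\frac{b(s)-b(s')}{a(s)-a(s')}.
\]
Let $\Psi'(s)=\sgn A(s,s)\,a'(s)$. Then $(a,b)=\Lambda\circ\Psi$ on $[0,1]$ for a single admissible curve $\Lambda$.
\end{lem}

\begin{proof}
Fix $s_0$. In a suitable real analytic coordinate $\sigma$ centred at $s_0$,
\[
a=a(s_0)\pm\sigma^m,\qquad b=\sum_jb_j\sigma^j.
\]
Let $l$ be the greatest common divisor of $m$ and all $j\ge1$ with $b_j\ne0$. Put $h=\sigma^l$ and $n=m/l$. We have
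\[
a(s)-a(s')=\pm\prod_{\zeta^m=1}(\sigma-\zeta\sigma').
\]
The factor $\sigma-\zeta\sigma'$ divides $b(s)-b(s')$ exactly when $\zeta^j=1$ for all $j$ with $b_j\ne0$, that is, when $\zeta^l=1$. So, up to a nonvanishing factor,
\[
A=\frac{h^n-(h')^n}{h-h'},\qquad\text{where }h'=(\sigma')^l.
\]
Thus $A(s,s)$ is a nonvanishing real multiple of $h^{n-1}$, and $d\Psi=\pm n|h|^{n-1}dh$. Replacing $h$ by $-h$ if necessary, we get $\Psi-\Psi(s_0)=|h|^{n-1}h$. This proves the assertion near $s_0$.

Now cover $[0,1]$ by relatively open intervals $I_1,\dots,I_k$ with $I_j\cap I_{j+1}\ne\emptyset$, such that $(a,b)=\Lambda_j\circ\Psi$ on $I_j$. Here $\Lambda_j$ is admissible on an open interval $T_j\supset\Psi(I_j)$. Suppose that $\Lambda_1,\dots,\Lambda_j$ have been glued into an admissible curve on the interval $T_1\cup\dots\cup T_j$. This curve agrees with $\Lambda_{j+1}$ on $\Psi(I_j\cap I_{j+1})$, which is a nontrivial interval. The two curves therefore agree on the intersection of their domains, and the gluing continues.
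\end{proof}

\begin{proof}[Proof of Proposition \ref{unfold}]
\emph{Definition of $\psi$.} Fix $t_1\in(-1,0)$ and let $Y=[-1,1]\times[-1,t_1]$. The numerator and denominator of
\begin{equation}\label{quot}
\frac{g(\xi,y)-g(\xi',y)}{\chi(\xi,y)-\chi(\xi',y)}
\end{equation}
extend holomorphically to a convex, conjugation invariant neighbourhood of $\overline D\times\overline D\times Y$ in $\mathbb C^6$. Write \eqref{quot} as $B/A$ by Lemma \ref{coprime}, and put
\[
\mu(\xi,y)=A(\xi,\xi,y),\qquad \alpha=\sgn\mu.
\]
The uniqueness of $A$ shows that different choices of $t_1$ give the same $\alpha$ up to one overall sign. So $\alpha$ can be defined consistently for all $t\in[-1,0)$.

Near a point where $\nabla_h\chi\ne0$, the identity $\nabla_hg=v^3\nabla_h\chi$ shows that $g$ is an analytic function of $(\chi,y)$. The quotient \eqref{quot} is then holomorphic near the corresponding diagonal point, and so $\mu\neq0$ there. Thus $\alpha$ is locally constant and nonzero on $\{\nabla_h\chi\ne0\}$.

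On any segment, either $\alpha$ is constant or $\nabla_h\chi$ has a zero. In the second case we apply the triangle inequality through that zero. In both cases $\alpha\nabla_h\chi$ obeys the same Lipschitz bound as $\nabla_h\chi$. For each $y$, its horizontal curl vanishes where $\nabla_h\chi\ne0$, and almost everywhere on the zero set. Hence
\[
\psi(\xi,y)=\int_0^1(\alpha\nabla_h\chi)(\sigma\xi,y)\cdot\xi\,d\sigma
\]
satisfies (i).

\medskip
\emph{Restriction to generic segments.} Put $\ell(s)=\xi+s(\xi'-\xi)$. In a small complex neighbourhood of $[0,1]^2\times\overline D\times\overline D\times Y$ in $\mathbb C^8$, consider
\[
\mathcal Z=\big\{(s,s',\xi,\xi',y):\ A(\ell(s),\ell(s'),y)=B(\ell(s),\ell(s'),y)=0\big\}.
\]
Where $s\ne s'$, the map $(\xi,\xi')\mapsto(\ell(s),\ell(s'))$ is invertible, so $\mathcal Z$ has codimension at least two. In the hyperplane $s=s'$, the set $\mathcal Z$ lies in the proper analytic subset $\{\mu(\ell(s),y)=0\}$. Therefore $\dim_{\mathbb C}\mathcal Z\le6$.

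Decompose $\mathcal Z$ into countably many connected complex manifolds, on each of which the projection to $(\xi,\xi',y)\in\mathbb C^6$ has constant rank. The pieces of rank at most five project into a countable union of complex submanifolds of dimension at most five. This union meets $\R^6$ in a null set. The pieces of rank six have countable fibres.

So for almost every real $(\xi,\xi',y)$, the restrictions of $A$ and $B$ have only countably many common complex zeros $(s,s')$, and are relatively prime at every point. For almost every $(\xi,\xi',y)$ the function $\chi(\ell(s),y)$ is also nonconstant.

For these parameters we apply Lemma \ref{oneD} to $\chi$, $g$ and $\psi$ along $\ell$. The first component of $\Lambda$ is $1$-Lipschitz. Since $\nabla_hg=v^3\nabla_h\chi$, the second is Lipschitz on the range of $\psi\circ\ell$, with constant $\max_{\overline D}|v^3(\cdot,y)|$. Thus
\begin{equation}\label{lip}
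\begin{aligned}
|\chi(\xi,y)-\chi(\xi',y)|&\le|\psi(\xi,y)-\psi(\xi',y)|,\\
|g(\xi,y)-g(\xi',y)|&\le\max_{\overline D}|v^3(\cdot,y)|\ |\psi(\xi,y)-\psi(\xi',y)|.
\end{aligned}
\end{equation}
By continuity, \eqref{lip} holds for \emph{all} $(\xi,\xi',y)$.

\medskip
\emph{Proof of (ii) and (iii).} The existence of $X_y$ and $G_y$, and the bound on $f_y$, follow from \eqref{lip}. Suppose that $\psi_-(y)<\psi_+(y)$, and join a minimum point of $\psi(\cdot,y)$ to a maximum point by a segment. Along it, $\chi$ is analytic and nonconstant, so its derivative has finitely many zeros. Between consecutive zeros $\psi=\pm\chi+\text{const}$. This gives the description of $X_y$.

If $\xi\in D$ and $\nabla_h\chi(\xi,y)\ne0$, then $\psi$ is a local coordinate on a short segment through $\xi$. Hence $X_y$ and $G_y$ are differentiable at $\psi(\xi,y)$, with $G_y'=v^3X_y'$. This says that $v^3=f_y(\psi)$ at $\xi$. Finally, a change of variables gives
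\[
\gamma(\xi,y)=\int_0^1(v^3\nabla_h\psi)(\sigma\xi,y)\cdot\xi\,d\sigma,
\]
which is locally Lipschitz by (i).
\end{proof}

\section{Estimate of $\psi$}\label{s5}

Define
\[
Z^+=\psi_+-\psi,\quad Z^-=\psi-\psi_-,\quad
J^+=\int_\psi^{\psi_+}f_y\,d\tau,\quad J^-=\int_{\psi_-}^{\psi}f_y\,d\tau.
\]
Then
\begin{equation}\label{flux}
Z^\pm\ge0,\qquad |J^\pm|\le\max_{\overline D}|v^3(\cdot,y)|\ Z^\pm.
\end{equation}
On a compact time interval, choose $L>\max|v^3|$. On each plane $L\psi+\gamma$ is an increasing function of $\psi$, so
\[
LZ^++J^+=\max_{\overline D}(L\psi+\gamma)-(L\psi+\gamma).
\]
The same reasoning applies to $J^-$. Hence $Z^\pm$, $\nabla_hZ^\pm$ and $J^\pm$ are locally Lipschitz in $(x,t)$.

\begin{prop}\label{sub}
In the sense of distributions on $\cC\times(-1,0)$,
\begin{equation}\label{subsol}
\partial_tZ^\pm+v^h\cdot\nabla_hZ^\pm+\partial_3J^\pm-\Delta Z^\pm\le C_1.
\end{equation}
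\end{prop}

\begin{proof}
Replacing $\psi$ by $-\psi$ exchanges the two signs. We therefore treat only $Z=Z^+$ and $J=J^+$.

Fix $\xi\in D$ and $y_0$ with $Z(\xi,y_0)>0$. Let
\[
\psi(\xi,y_0)=\tau_0<\tau_1<\dots<\tau_n=\psi_+(y_0),
\]
where $\tau_1,\dots,\tau_{n-1}$ are the corners of $X_{y_0}$ between $\tau_0$ and $\tau_n$. Let $\epsilon_i$ be the slope of $X_{y_0}$ on $(\tau_{i-1},\tau_i)$, so that $\epsilon_{i+1}=-\epsilon_i$.

Put $\xi_0=\xi$, and let $\xi_n\in\overline D$ be a maximum point of $\psi(\cdot,y_0)$. For $0<i<n$, let $\xi_i\in D$ be the first point of the segment from $\xi_0$ to $\xi_n$ at which $\psi(\cdot,y_0)=\tau_i$. These points occur in order along the segment. We keep them fixed and set
\[
\mathcal T[w](y)=\sum_{i=1}^n\epsilon_i\big(w(\xi_i,y)-w(\xi_{i-1},y)\big).
\]
The segment has length at most $2$. Hence, independently of $n$,
\begin{equation}\label{Tb}
|\mathcal T[w](y)|\le2\max_{\overline D}|\nabla_hw(\cdot,y)|.
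\end{equation}

For $y$ near $y_0$, the values $\psi(\xi_i,y)$ still increase with $i$. We have $\epsilon_iX_y'\le1$, $L+f_y>0$ and $G_y'=f_yX_y'$. Integrating between these values, we find
\begin{equation}\label{touch}
Z(\xi,y)\ge\mathcal T[\chi](y),\qquad (LZ+J)(\xi,y)\ge\mathcal T[L\chi+g](y),
\end{equation}
with equality in both at $y=y_0$.

Thus, as a function of $x_3$, $Z$ is touched from below at every point by a smooth function whose second derivative is bounded, locally uniformly in $t$. This follows from \eqref{Tb} and \eqref{touch} where $Z>0$. Where $Z=0$ we use the zero function. So $Z$ is semiconvex in $x_3$, and its distributional derivative $\partial_3^2Z$ dominates the pointwise one, which exists almost everywhere. All the other terms in \eqref{subsol} are locally bounded functions. It is therefore enough to prove \eqref{subsol} pointwise almost everywhere.

Take a point $(\xi,y_0)$ at which these derivatives exist and $\nabla_h\chi\neq0$. By analyticity, almost every point is of this kind, and $Z>0$ at such a point. From \eqref{touch},
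\[
\partial_tZ=\mathcal T[\partial_t\chi],\qquad
\partial_3J=\mathcal T[\partial_3g],\qquad
\partial_3^2Z\ge\mathcal T[\partial_3^2\chi].
\]
By \eqref{chi2},
\[
\partial_tZ+\partial_3J-\partial_3^2Z\le\mathcal T[\mathcal H\chi]
=-\epsilon_1\mathcal H\chi(\xi_0)+2\sum_{i=1}^{n-1}\epsilon_i\mathcal H\chi(\xi_i)+\epsilon_n\mathcal H\chi(\xi_n).
\]

Near $\xi_0$ we have $Z(\cdot,y_0)=\text{const}-\epsilon_1\chi$, so the first term equals $\mathcal HZ(\xi_0)$. For $0<i<n$, the function $\epsilon_iX_{y_0}$ has a local maximum at $\tau_i$. Hence $\epsilon_i\chi(\cdot,y_0)$ has a local maximum at $\xi_i$, and $\epsilon_i\mathcal H\chi(\xi_i)\le0$. The same is true for $i=n$ if $\xi_n\in D$. If $\xi_n\in\partial D$, the last term is at most $C_1$ by \eqref{chi2}. This proves \eqref{subsol}.
\end{proof}

The sums $M=Z^++Z^-=\psi_+-\psi_-$ and $F=J^++J^-$ depend only on $y$. Adding the two inequalities \eqref{subsol}, we see that
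\begin{equation}\label{defm}
\fm=2C_1-\big(\partial_tM+\partial_3F-\partial_3^2M\big)
\end{equation}
is a nonnegative Radon measure on $(-1,1)\times(-1,0)$.

\begin{prop}\label{crit}
We have
\begin{equation}\label{mass}
\sup_{-1\le t<0}\int_{|x_3|\le1-d}M(x_3,t)\,dx_3+\fm\big(\{|x_3|\le1-d\}\times(-1,0)\big)<\infty,
\end{equation}
and, in the sense of distributions on $\cC\times(-1,0)$,
\begin{equation}\label{super}
\partial_tZ^\pm+v^h\cdot\nabla_hZ^\pm+\partial_3J^\pm-\Delta Z^\pm\ge-\,dx_h\otimes\fm.
\end{equation}
\end{prop}

\begin{proof}
Take $0\le\eta\in C_c^\infty(-1,1)$ with $\eta=1$ for $|x_3|\le1-d$. Since $M\le2\max_{\overline D}|\Omega|$, both $M$ and $F$ are bounded for $|x_3|\ge1-d$, by \eqref{collar} and \eqref{flux}. Testing \eqref{defm} with $\eta$ gives, for $-1<t<0$,
\[
\int\eta M(t)\,dx_3+\int_{(-1,1)\times(-1,t)}\eta\,d\fm\le\int\eta M(-1)\,dx_3+C.
\]
This is \eqref{mass}. The two left-hand sides in \eqref{subsol} add up to $2C_1-dx_h\otimes\fm$, and each is at most $C_1$. This gives \eqref{super}.
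\end{proof}

\section{Estimate of $v$}\label{s6}

\subsection{Scaled energies}

The next proof is a local version of the argument in \cite{SZ}.

\begin{prop}\label{typeI}
For all centres in $\cC_{3d}\times[-\frac12,0)$ and all $0<r\le d/4$,
\[
\mathsf A(r)+\mathsf E(r)+\mathsf C(r)+\mathsf D(r)\le C.
\]
\end{prop}

\begin{proof}
Let $\bar\chi=\chi-\chi(0,x_3,t)$. Then $|\bar\chi|\le M$ by \eqref{lip}, and $\Delta v=-\curl\curl(\bar\chi e_3)$.

Let $\zeta\in C_c^\infty(B_1)$ be a radial mollifier, and write $w_\lambda=\lambda^{-3}w(\cdot/\lambda)$. By Newton's theorem, $\zeta-\zeta_2=\Delta\Theta$ with $\Theta\in C_c^\infty(B_2)$. For $x\in\cC_{2d}$ and $\lambda\le d/2$, \eqref{mass} gives
\[
|v*\zeta_\lambda-v*\zeta_{2\lambda}|(x)=\lambda^2|\Delta v*\Theta_\lambda|(x)
\lesssim\lambda^{-3}\int_{B_{2\lambda}(x)}|\bar\chi|\lesssim\lambda^{-1}.
\]
We sum over dyadic scales and use $v\in L^\infty_tL^2_x$ at the largest one. This yields $|v*\zeta_\lambda|\lesssim\lambda^{-1}$ on $\cC_{2d}\times[-1,0)$.

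Now fix a centre and $r\le d/2$. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $1_{B_{2r}}|\nabla v|$. For $\lambda\le r$ we have $|v-v*\zeta_\lambda|\lesssim\lambda\mathcal M$ on $B_r$. Choosing $\lambda=\min(r,\mathcal M^{-1/2})$, as in Hedberg's inequality, gives $|v|\lesssim\mathcal M^{1/2}+r^{-1}$. Hence
\[
\int_{B_r}|v|^4\lesssim\int_{B_{2r}}|\nabla v|^2+\frac1r,
\qquad\text{and so}\qquad \mathsf C(r)\lesssim\big(1+\mathsf E(2r)\big)^{3/4}.
\]

Put $\Phi=\mathsf C+\mathsf D$. By Lemma \ref{known}(d), for $\theta\le1/4$,
\[
\Phi(\theta r)\lesssim\theta\,\mathsf D(r)+\theta^{-2}\mathsf C(r/4)
\lesssim\theta\,\Phi(r)+\theta^{-2}\big(1+\Phi(r)\big)^{3/4}.
\]
For a fixed small $\theta$, Young's inequality gives $\Phi(\theta r)\le\frac12\Phi(r)+C$. Since $\Phi(d/2)$ is bounded uniformly in the centre, iteration bounds $\Phi(r)$ for all $r\le d/2$. Lemma \ref{known}(d) then bounds $\mathsf A+\mathsf E$.
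\end{proof}

\subsection{Connected sets of large velocity}

\begin{lem}\label{short}
For every $\varepsilon>0$ there is $K\ge1$ with the following property. If $0<r\le1/K$ and $-\frac12\le t<0$, then every connected subset of
\[
\{x\in\overline\cC:\ |v(x,t)|\ge\varepsilon/r\}
\]
has diameter at most $Kr$.
\end{lem}

\begin{proof}
Otherwise there are $r_n\le1/n$, times $t_n$ and such connected sets $S_n$ of diameter greater than $nr_n$. By \eqref{collar}, $S_n\subset\cC_{4d}$ for large $n$. Pick $x_n\in S_n$, put $R_n=\sqrt n\,r_n\to0$, and let
\[
v_n(x,t)=R_nv(x_n+R_nx,\ t_n+R_n^2t),
\]
with the corresponding pressures. By Proposition \ref{typeI} and Lemma \ref{known}(c), a subsequence converges to a suitable weak solution in $Q_2$.

Let $0\le\sigma\le1$. Since $S_n$ is connected, for large $n$ the sphere $|x|=\sigma$ contains a point where $|v_n(\cdot,0)|\ge\varepsilon\sqrt n$. By Lemma \ref{known}(c), any accumulation point of these points is singular for the limit at time $0$. So the Lipschitz map $x\mapsto|x|$ takes the singular set onto a set containing $[0,1]$. This contradicts Lemma \ref{known}(a).
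\end{proof}

\section{Rescaling and proof of main theorem}\label{s7}

\subsection{Rescaling}

Since $(0,0)$ is singular, there are $t_k\uparrow0$ and $x_k\in\cC_{4d}$ with
\[
r_k^{-1}:=|v(x_k,t_k)|=\max_{\overline\cC\times[-1,t_k]}|v|\longrightarrow\infty.
\]
Let $v_k(x,t)=r_kv(x_k+r_kx,\ t_k+r_k^2t)$. We rescale $\chi$, $\psi$ and $Z^\pm$ in the same way, and $J^\pm$ with the factor $r_k^2$. Then \eqref{super} holds for the rescaled functions, with $\fm$ replaced by its push-forward $\fm_k$. Masses are unchanged, so \eqref{mass} gives
\begin{equation}\label{vanish}
\fm_k\big([-R,R]\times[-1,0]\big)\longrightarrow0\qquad\text{for every }R>0.
\end{equation}

On the rescaled cylinder, for $-1\le t\le0$ and large $k$, we have
\begin{equation}\label{unif}
|v_k|\le1,\qquad |J_k^\pm|\le Z_k^\pm,\qquad \sum_{j=1}^3|\nabla^jv_k|+|\partial_t\Omega_k|\le C.
\end{equation}
The spatial derivatives are bounded by Lemma \ref{known}(b), Proposition \ref{typeI} and \eqref{collar}. The time derivative is bounded by the vorticity equation. By Proposition \ref{unfold}(i), $\nabla_h\psi_k$ is bounded and Lipschitz in $(x,t)$ on this set, uniformly in $k$.

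\begin{lem}\label{nontriv}
Along a subsequence, there are a ball $B_{\rho_1}(\bar x)$, a horizontal unit vector $\nu$ and $\varepsilon>0$, all independent of $k$, such that
\[
|v_k^3(\cdot,0)|\ge\varepsilon,\qquad \nu\cdot\nabla_h\chi_k(\cdot,0)\ge\varepsilon\qquad\text{on }B_{\rho_1}(\bar x).
\]
\end{lem}

\begin{proof}
A subsequence of $v_k(\cdot,0)$ converges in $C^2_{\rm loc}(\R^3)$ to a divergence free field $V$. It satisfies $|V|\le1=|V(0)|$ and $(\curl V)^3=0$. By Proposition \ref{typeI},
\begin{equation}\label{morrey}
\int_{B_R}|V|^2\lesssim R\qquad\text{for all }R>0.
\end{equation}
It suffices to show that $V^3\curl V\not\equiv0$.

Suppose the contrary. Then $\Delta V^3=0$ on the open set $\{V^3\ne0\}$ and on the interior of its complement, hence everywhere. So $V^3$ is constant, and $V^3=0$ by \eqref{morrey}. Now $V^h$ is bounded, divergence free and curl free on each horizontal plane, so it depends only on $x_3$. By \eqref{morrey} again, $V=0$. This contradicts $|V(0)|=1$.
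\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{local}]
We work in the rescaled variables with $k$ large, and omit the index $k$ except on $\fm_k$. Let $K$ be given by Lemma \ref{short} for the $\varepsilon$ of Lemma \ref{nontriv}, and put $\delta=\varepsilon\rho_1/3$.

Fix a height $z$ with $|z-\bar x_3|\le\rho_1/2$, and let $y=(z,0)$. Consider the segment of length $\rho_1$ with direction $\nu$ and midpoint $(\bar x_h,z)$. On it, $\psi$ is strictly monotone and covers an interval of length at least $3\delta$. On this interval $|f_y|\ge\varepsilon$.

Choose $\tau$ in the middle third of the interval such that $X_y(\tau)$ is a regular value of $\chi(\cdot,y)$. This is possible by Sard's theorem and Proposition \ref{unfold}(ii). By Proposition \ref{unfold}(iii), $|v^3|\ge\varepsilon$ on the \emph{whole} level set $\{\psi(\cdot,y)=\tau\}$ in the open disc. By \eqref{collar}, this level set avoids an annulus adjacent to the boundary of the disc. It is therefore a finite union of disjoint smooth Jordan curves. By Lemma \ref{short}, each has diameter at most $K$.

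On the annulus, $\psi-\tau$ has a fixed sign. Replacing $\psi$ by $-\psi$ if necessary, we assume that the sign is negative, and we write $Z=Z^+$, $J=J^+$. Let $\xi^*$ be a maximum point of $\psi(\cdot,y)$. Then $\psi(\xi^*,y)\ge\tau+\delta$, so one of the Jordan curves encloses $\xi^*$. Any point $\xi'$ of that curve satisfies
\[
|\xi'-\xi^*|\le K,\qquad \psi(\xi^*,y)-\psi(\xi',y)\ge\delta.
\]

Put $x^*=(\xi^*,z)$ and $x'=(\xi',z)$. We always have
\[
Z(\xi,x_3,t)\ge\psi(\xi^*,x_3,t)-\psi(\xi,x_3,t).
\]
For $|\xi-\xi^*|\le K+1$, the right-hand side is uniformly Lipschitz, since it is a line integral of $\nabla_h\psi$. Hence there is $\rho\in(0,1)$, independent of $k$ and $z$, such that
\begin{equation}\label{gap}
Z(\cdot,-\rho^2)\ge\delta/2\ \text{ on }B_\rho(x'),\qquad\text{while}\qquad Z(x^*,0)=0.
\end{equation}

Choose $N\ge2$ that bounds $|\dive_hv^h|$, using \eqref{unif}. Take $\beta$ from Lemma \ref{barrier}, translated so that it is centred at $x^*$. In the original variables $x'$ lies in $\cC_{4d}$, so the support of $\beta$ is inside the rescaled cylinder for large $k$. By \eqref{unif},
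\[
Z\big(\partial_t\beta+\Delta\beta+\dive_h(v^h\beta)\big)+J\,\partial_3\beta
\ge Z\big(\partial_t\beta+\Delta\beta-N|\nabla\beta|-N\beta\big)\ge0.
\]
Testing \eqref{super} with $\beta$ therefore gives, for $-\rho^2<t<0$,
\[
\int Z\beta(\cdot,-\rho^2)\,dx\le\int Z\beta(\cdot,t)\,dx+\int_{\R^3\times[-\rho^2,0)}\beta\,dx_h\,d\fm_k.
\]

By \eqref{gap}, the left-hand side is at least a constant $c_1>0$ independent of $k$ and $z$. The first term on the right tends to $0$ as $t\uparrow0$, because $Z$ is continuous, $Z(x^*,0)=0$, and $\beta$ is dominated by the heat kernel. In the last term we integrate the heat kernel in $x_h$. With $R=|\bar x_3|+\rho_1+K'$, we obtain
\[
c_1\le\int_{[-R,R]\times[-1,0)}(4\pi|t|)^{-1/2}e^{-(x_3-z)^2/(4|t|)}\,d\fm_k(x_3,t).
\]
This holds for every $z$ with $|z-\bar x_3|\le\rho_1/2$. Integration in $z$ yields
\[
c_1\rho_1\le\fm_k\big([-R,R]\times[-1,0]\big),
\]
which contradicts \eqref{vanish}.
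\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $T^*<\infty$. By analyticity, $\Omega\cdot e=0$ throughout $\mathbb D\times(0,T^*)$. The energy identity and the Calder\'on--Zygmund estimate give $v\in L^3$ and $P\in L^{3/2}$ on this set, and $(v,P)$ is suitable up to time $T^*$. By Theorem \ref{local}, after translation and scaling, every point $(x,T^*)$ is regular.

If $\mathbb D=\R^3$, Lemma \ref{known}(a) also bounds $v$ uniformly for large $|x|$ and $t$ near $T^*$. By compactness, $v$ is bounded on $\mathbb D\times[T^*/2,T^*)$. The $H^1$ energy estimate then continues the solution beyond $T^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{span}]
Suppose that the exceptional times accumulate in $(0,T^*)$. By analyticity in time,
\[
\det\big(\Omega(x,t),\Omega(x',t),\Omega(x'',t)\big)=0\qquad\text{for all }x,x',x'',t.
\]
Fix $t_0\in(0,T^*)$. A divergence free field in $L^2(\R^3)$ that is parallel to a fixed line vanishes. Also $\Omega(t_0)\ne0$, because $T^*<\infty$. So we can choose $x,x'$ with $\Omega(x,t)\times\Omega(x',t)\ne0$ for $t$ near $t_0$. Normalizing this product gives an analytic unit vector $e(t)$ with $\Omega(\cdot,t)\cdot e(t)\equiv0$. The scalar product of the vorticity equation with $e(t)$ is
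\[
\Omega\cdot\nabla\big(v\cdot e+\dot e\cdot x\big)=0.
\]

Suppose that $\dot e\ne0$ at some time. At that time, choose coordinates with $e=e_3$ and $\dot e=ae_1$, $a>0$. Write $\Omega=\curl(\chi e_3)$ and $h=v^3+ax_1$. On planes with $|x_3|$ large we have $|\nabla v|\le a/2$. So $(h,x_2)$ are global bi-Lipschitz coordinates on such a plane, and $\chi$ is a function of $h$ alone. Thus $\int|\Omega|^2dx_h$ is either zero or infinite there.

Since $\Omega\in L^2$, it vanishes for large $|x_3|$, and hence everywhere by analyticity. This contradicts the choice of $x$ and $x'$. Therefore $e$ is constant near $t_0$. Theorem \ref{main} now gives $T^*=\infty$, a contradiction.
\end{proof}

\end{document}
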